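# Quantitative unique continuation for the Neumann problem in $C^{1,\alpha}$ and $C^1$ domains of every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cai, Zhu and Zhuge proved an optimal doubling estimate for elliptic equations with vanishing Neumann data in planar $C^{1,\alpha}$ domains. In higher dimensions such estimates, and even strong unique continuation at the boundary, have required a $C^{1,1}$ boundary. We prove the optimal doubling estimate in $C^{1,\alpha}$ domains for every $\alpha>0$ and in every dimension. We also prove sharp nodal estimates in $C^1$ domains, including the bound $C\sqrt\lambda$ for Neumann eigenfunctions. The main tool is a Carleman estimate for the Neumann problem in Lipschitz domains with small constant.

## 1. Introduction

### Previous results

Consider $\operatorname{div}(A\nabla u)=0$, with $A$ symmetric, elliptic and Lipschitz. For the Dirichlet condition, boundary doubling holds in $C^{1,\mathrm{Dini}}$ domains [AE, KN]. Cauchy uniqueness [T] and the sharp nodal bound [LMNN] hold for the Laplacian in $C^1$ domains. For the Neumann condition, the best results known to us are the following.

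- **General dimension.** Adolfsson and Escauriaza [AE] proved boundary doubling in $C^{1,1}$ domains. Fazliani [F] and Chen and Yang [CY] proved the nodal bound $C\sqrt\lambda$ for Neumann eigenfunctions in $C^{1,1}$ domains. The recent extension to Robin eigenfunctions [LTY1] also assumes $C^{1,1}$. Below this regularity, flattening the boundary destroys the Lipschitz continuity of the coefficients.
- **The plane.** Cai, Zhu and Zhuge [CZZ] proved optimal bounds for the doubling index and the length of level curves in $C^{1,\alpha}$ or convex domains, and for the number of critical points in $C^{1,\alpha}$ domains. They use the stream function, and leave higher dimensions open. Related planar results, based on conformal maps, appear in [LTY2].

### New results

Let $d\ge2$ and $\Lambda\ge1$. Let $A$ be a symmetric matrix function on $\mathbb R^d$ with $\Lambda^{-1}I\le A\le\Lambda I$ and $\operatorname{Lip}A\le\Lambda$. Put $L=\operatorname{div}(A\nabla\cdot)$. The problem is local, so we take
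$$\Omega=\{(x',x_d):x_d>g(x')\},\qquad g(0)=0,\qquad \operatorname{Lip}g\le\Lambda .$$
Let $\omega$ be bounded and nondecreasing, with $|\nabla g(z)-\nabla g(z')|\le\omega(|z-z'|)$ at points of differentiability. We use two hypotheses:
$$\text{(D)}\quad\int_0^1\omega(r)^{1/8}\,\frac{dr}r<\infty,\qquad\qquad \text{(F)}\quad\omega(0+)<\omega_* .$$
Here $\omega_*=\omega_*(d,\Lambda)>0$ is a small constant. Condition (D) covers all $C^{1,\alpha}$ domains and implies (F). Condition (F) covers all $C^1$ domains and Lipschitz domains with small constant.

A *Neumann solution in a ball $B$* is a function $u\in H^1(\Omega\cap B)$ with $\int_\Omega A\nabla u\cdot\nabla\psi=0$ for all $\psi\in C_c^\infty(B)$. Write $B_r=B(0,r)$ and $M(x,r)=\|u\|_{L^2(\Omega\cap B(x,r))}$.

Each theorem below asserts the existence of constants $\theta\in(0,\frac12)$, $R_0>0$ and $C$, depending only on $d,\Lambda,\omega$. It applies to every Neumann solution in $B_R$, $R\le R_0$, with $M(0,\theta R)>0$. We put
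$$N=\log_2\frac{M(0,R)}{M(0,\theta R)} .$$

**Theorem 1 (doubling).** *Assume (D). Then*
$$M(x,2r)\le 2^{CN}M(x,r)\qquad\text{for all }x\in\overline\Omega\cap B_{\theta R},\ 0<r\le\theta R .$$
*In particular, a Neumann solution that vanishes to infinite order at a boundary point vanishes identically near that point.*

**Theorem 2 (zero sets).** *Assume (F).*

*(a) The set $\{u=0\}\cap\partial\Omega\cap B_{\theta R}$ has upper Minkowski dimension at most $d-1-\sigma$, where $\sigma=\sigma(d,\Lambda)>0$. In particular it has surface measure zero.*

*(b) If $A$ is constant, or if $d=2$, then $\mathcal H^{d-1}(\{u=0\}\cap\overline\Omega\cap B_{\theta R})\le CNR^{d-1}$.*

Other level sets are covered by considering $u-t$. Homogeneous harmonic polynomials that are even in $x_d$ show that the linear dependence on $N$ is optimal in both theorems.

**Corollary 3.** *Let $D\subset\mathbb R^n$, $n\ge2$, be a bounded connected $C^1$ domain. Let $\phi$ be a Neumann eigenfunction of $-\Delta$ with eigenvalue $\lambda>0$. Then*
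$$\mathcal H^{n-1}(\{\phi=0\})\le C_D\sqrt\lambda .$$
*If $D$ is $C^{1,\alpha}$, the vanishing order of $\phi$ is at most $C_D\sqrt\lambda$ at every point of $\overline D$.*

**Theorem 4 (critical sets).** *Let $g\in C^{1,\alpha}$, and put $N'=\log_2\big(\|\nabla u\|_{L^2(\Omega\cap B_R)}/\|\nabla u\|_{L^2(\Omega\cap B_{\theta R})}\big)$, assuming the denominator is nonzero. Then*
$$\mathcal H^{d-2}(\{\nabla u=0\}\cap\overline\Omega\cap B_{\theta R})\le e^{C(1+N')^2}R^{d-2}.$$

Theorem 1 extends the $C^{1,\alpha}$ case of [CZZ, Theorem 1.2] to every dimension, with the same coefficients and the same bound. Theorem 2 lowers $C^{1,\alpha}$ to $C^1$ in [CZZ, Theorem 1.3], and extends that theorem to every dimension for the Laplacian. Corollary 3 lowers $C^{1,1}$ to $C^1$ in [F, CY]. Theorem 4 is a higher-dimensional counterpart of [CZZ, Theorem 1.1], whose linear bound is better when $d=2$. We do not treat general convex domains, and (D) is stronger than the Dini condition.

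### Method

As in the Dirichlet theory [AE, KN], we move the centre a distance $b$ into the domain. A radial Carleman weight then increases in the inward direction, with slope comparable to $b$. This is the sign used for smooth boundaries by Lebeau and Robbiano [LR].

The new step is to couple two estimates, neither of which has boundary terms. An explicit half-space estimate, which tolerates bounded measurable perturbations, controls a thin boundary layer by a small multiple of a thicker layer. The interior Carleman estimate, applied in the original coordinates, controls the derivative along the gradient of the weight. This direction is transversal to the boundary, so the thicker layer is in turn controlled by the thin one. All losses are powers of $b$. We can therefore take $b$ to be a small power of the flatness and sum over scales.

## 2. Standard facts

Here radii are at most $1$, and $C$ and $c,\gamma\in(0,1)$ depend only on $d,\Lambda$. The function $u$ is a Neumann solution in the largest ball that appears.

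**(S1)** Caccioppoli's inequality, local boundedness and the De Giorgi–Nash Hölder estimate hold up to the boundary. Indeed, the map $x\mapsto(x',x_d-g(x'))$ followed by even reflection gives an interior equation with bounded measurable coefficients. In particular $M(0,\theta R)\le C\theta^{d/2}M(0,R)$, so $N\ge1$ when $\theta$ is small.

**(S2)** (Interior three-ball and doubling inequalities [GL, ARRV].) If $B(x,Cr)\subset\Omega$, then $M(x,2r)\le CM(x,r)^\gamma M(x,Cr)^{1-\gamma}$. If $B(x,h)\subset\Omega$ and $M(x,h)\le2^nM(x,ch)$ with $n\ge1$, then $M(x,2r)\le2^{Cn}M(x,r)$ for all $r\le ch$.

**(S3)** (Cauchy stability in Lipschitz domains [ZZ, Lemma 4.1]; see also [ARRV].) For $x\in\partial\Omega$,
$$M(x,cr)\le C\Big(r^{d/2}\sup_{\partial\Omega\cap B(x,r)}|u|\Big)^\gamma M(x,r)^{1-\gamma}.$$

**(S4)** If $A$ is constant [DF, Li], or if $d=2$ ([Al]; see [CZZ, Lemma 5.4]), then for $B(x,Cr)\subset\Omega$,
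$$\mathcal H^{d-1}(\{u=0\}\cap B(x,r))\le Cr^{d-1}\Big(1+\log\frac{M(x,Cr)}{M(x,r)}\Big).$$

## 3. The Carleman estimate

In Sections 3 and 4, constants depend only on $d$, and $\|\cdot\|$ is the $L^2$ norm. Call $(A,\Omega)$ *$\varepsilon$-flat* if
$$g(0)=0,\qquad\operatorname{Lip}g\le\varepsilon,\qquad |A-I|+|\nabla A|\le\varepsilon\ \text{ in }B_2 .$$
For $0<b\le\frac18$ define
$$p=be_d,\qquad \varrho=|x-p|,\qquad \varphi=\frac{\varrho^{-b}-1}{b},\qquad \mathcal A=B_2\setminus\overline{B(p,1/64)} .$$
On $\{1/128<\varrho<4\}$, the derivatives of $\varphi$ of each order are bounded uniformly in $b$. On this set we also have
$$\varphi=-\log\varrho+O(b),\qquad \partial_d\varphi=\varrho^{-b-2}(b-x_d).\tag{1}$$

Throughout this section, $(A,\Omega)$ is $\varepsilon$-flat and
$$\delta:=c_0b^4,\qquad \varepsilon\le\delta,\qquad \tau\ge\delta^{-2}.\tag{2}$$
The small constant $c_0=c_0(d)\le1$ is fixed at the end of the section, and the other constants in this section do not depend on it. Note that $b\ge\tau^{-1/8}$ and that $b^2\tau\ge c_0^{-2}$ is large.

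**Proposition 5.** *Let $v\in H^1(\Omega)$ and $f,F,\operatorname{div}F\in L^2(\Omega)$ vanish outside a compact subset of $\mathcal A$. Suppose that*
$$\int_\Omega A\nabla v\cdot\nabla\psi=\int_\Omega (f\psi+F\cdot\nabla\psi)\qquad\text{for all }\psi\in H^1(\Omega).\tag{3}$$
*Then*
$$b^{5/2}\tau^{3/2}\|e^{\tau\varphi}v\|\le C\mathcal F,\qquad\text{where }\ \mathcal F=\big\|e^{\tau\varphi}(|f|+\tau|F|+|\operatorname{div}F|)\big\| .$$

The function $v$ need not vanish on $\partial\Omega$. The proof uses two lemmas.

**Lemma 6.** *Let $\mathbb H=\{(z,y):z\in\mathbb R^{d-1},\ y>0\}$. Let $0<\mu\le\tau$ and $K\ge1$, and let $a\in\mathbb R^{d-1}$ satisfy $|a|\le K\tau$. Suppose that $U\in H^1(\mathbb H)$ and $f,F\in L^2(\mathbb H)$ have bounded support, and that $\int_{\mathbb H}\nabla U\cdot\nabla\psi=\int_{\mathbb H}(f\psi+F\cdot\nabla\psi)$ for all $\psi\in H^1(\mathbb H)$. Then*
$$\|e^{a\cdot z-\mu y}U\|\le C_K\,\mu^{-2}\big\|e^{a\cdot z+\mu y}(|f|+\tau|F|)\big\| .$$

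*Proof.* Fix $\xi\in\mathbb R^{d-1}$. Put $\zeta=\xi+ia$ and $\widehat U(y)=\int e^{-i\zeta\cdot z}U(z,y)\,dz$. This is the Fourier transform of $e^{a\cdot z}U$ in $z$. Define $\widehat f$ and $\widehat F=(\widehat F',\widehat F_d)$ in the same way. Choose $\lambda$ with
$$\lambda^2=\zeta\cdot\zeta=|\xi|^2-|a|^2+2ia\cdot\xi,\qquad \operatorname{Re}\lambda\ge0 .$$
For $y>0$ and $s\ge 0$ set
$$G_y(s)=\begin{cases}\dfrac{e^{-\lambda|y-s|}+e^{-\lambda(y+s)}}{2\lambda},&|\lambda|>\mu/2,\\[2mm] -\dfrac{\sinh(\lambda(s-y)_+)}{\lambda},&|\lambda|\le\mu/2,\end{cases}$$
with the value $-(s-y)_+$ if $\lambda=0$. In both cases
$$-G_y''+\lambda^2G_y=\delta_y,\qquad G_y'(0)=0,\qquad \mu|G_y(s)|+|G_y'(s)|\le Ce^{3\mu s/4},$$
where $\delta_y$ is the Dirac mass. Since the supports are bounded, we may test the equation with $e^{-i\zeta\cdot z}G_y(s)$. This gives
$$\widehat U(y)=\int_0^\infty\big[(\widehat f-i\zeta\cdot\widehat F')G_y+\widehat F_d\,G_y'\big]\,ds .$$

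Put $H=|\widehat f|+\tau|\widehat F|$. If $|\xi|\le2K\tau$, then
$$|\widehat U(y)|\le C_K\mu^{-1}\int_0^\infty e^{3\mu s/4}H\,ds\le C_K\mu^{-3/2}\|e^{\mu s}H\|_{L^2(0,\infty)} .$$
Hence $\|e^{-\mu y}\widehat U\|\le C_K\mu^{-2}\|e^{\mu s}H\|$.

If $|\xi|>2K\tau$, then $\operatorname{Re}\lambda\ge|\xi|/2>\mu/2$, and $|\xi||G_y|+|G_y'|\le Ce^{-|\xi||y-s|/2}$. Young's inequality gives $\|\widehat U\|\le C\tau^{-2}\|H\|$, which is stronger. Plancherel's theorem in $\xi$ finishes the proof. ∎

The next lemma is the classical interior estimate, with the transport term retained.

**Lemma 7.** *If $W\in H^2$ has compact support in $\mathcal A$, and $X=A\nabla\varphi$, then*
$$b^{1/2}\tau^{3/2}\|W\|+\tau\|X\cdot\nabla W\|\le C\|e^{\tau\varphi}L(e^{-\tau\varphi}W)\| .$$

*Proof.* Put $q=X\cdot\nabla\varphi$, $h=(1+\frac b2)\varrho^{-b-2}$ and $m=\frac12\Delta\varphi+h$. Define
$$SW=LW+\tau^2qW,\qquad TW=-2\tau(X\cdot\nabla W+mW).$$
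Then $e^{\tau\varphi}L(e^{-\tau\varphi}W)=SW+TW+O(\tau|W|)$. Integration by parts gives
$$\begin{aligned}\frac{\langle SW,TW\rangle}{2\tau}=\int\Big[&a_{ij}\,\partial_iX_k\,\partial_jW\partial_kW-\tfrac12\operatorname{div}(a_{ij}X)\,\partial_iW\partial_jW+mA\nabla W\cdot\nabla W\\&+WA\nabla W\cdot\nabla m+\tau^2\big(\tfrac12\operatorname{div}(qX)-qm\big)W^2\Big].\end{aligned}$$
Up to an error $O(\varepsilon+\tau^{-1})(|\nabla W|^2+\tau^2W^2)$, the integrand equals
$$\nabla^2\varphi(\nabla W,\nabla W)+h|\nabla W|^2+\tau^2\big(\nabla^2\varphi(\nabla\varphi,\nabla\varphi)-h|\nabla\varphi|^2\big)W^2 .$$
The Hessian of $\varphi$ has radial eigenvalue $(1+b)\varrho^{-b-2}$ and tangential eigenvalue $-\varrho^{-b-2}$. The last expression is therefore at least $cb(|\nabla W|^2+\tau^2W^2)$, and by (2) it absorbs the error. Thus
$$\|SW+TW\|^2\ge\|TW\|^2+cb\tau^3\|W\|^2 .$$
Since $b\tau$ is large, all terms $O(\tau\|W\|)$ can be absorbed, and the lemma follows. ∎

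*Proof of Proposition 5.* Put $y=x_d-g(x')$ and $w=e^{\tau\varphi}v$. Let $\mu=c_1b\tau$, with $c_1=c_1(d)$ chosen in Step 1. We measure $w$ in a thin layer and in a thicker one:
$$Z_1=\tau^2\|w\|_{L^2(0<y<4/\tau)},\qquad Z_2=\tau^2\|e^{-\mu y}w\|_{L^2(\Omega)} .$$
For a Lipschitz function $0\le\kappa\le1$, testing (3) with $\kappa^2e^{2\tau\varphi}v$ gives
$$\tau\|\kappa e^{\tau\varphi}\nabla v\|\le C\big(\mathcal F+\tau\|(|\nabla\kappa|+\tau\kappa)w\|\big).\tag{4}$$

**Step 1: the thin layer.** We claim that
$$Z_1\le Cb^{-2}(\mathcal F+\delta Z_2).\tag{5}$$
In this step only, we use the coordinates $(z,y)=(x',x_d-g(x'))$, which have Jacobian $1$. Equation (3) keeps its form on $\mathbb H$, with data $\widetilde A,\widetilde F$ satisfying $|\widetilde A-I|\le C\varepsilon$ on $\operatorname{supp}v$ and $|\widetilde F|\le C|F|$.

Let $\ell=(\delta\tau)^{-1}$. By (2),
$$4/\tau\le\ell\le\delta,\qquad \tau\ell^2\le1,\qquad \tau\varepsilon\ell\le1 .$$
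For $z_j\in\ell\mathbb Z^{d-1}$, let $Q_j=\{|z-z_j|_\infty\le2\ell,\ 0\le y\le2\ell\}$. Take a cutoff $0\le\chi_j\le1$ supported in $Q_j$, equal to $1$ on $\{|z-z_j|_\infty\le\ell,\ 0\le y\le\ell\}$, with $|\nabla\chi_j|\le C\delta\tau$. We consider only those $j$ for which $Q_j$ meets $\operatorname{supp}v$.

The function $U=\chi_jv$ satisfies the equation of Lemma 6 with data
$$f_j=\chi_jf+(\widetilde F-\widetilde A\nabla v)\cdot\nabla\chi_j,\qquad F_j=\chi_j\widetilde F+v\nabla\chi_j+\chi_j(I-\widetilde A)\nabla v .$$
These are supported in $Q_j$ and satisfy
$$|f_j|+\tau|F_j|\le C\big(|f|+\tau|F|+\delta\tau|\nabla v|+\delta\tau^2|v|\big).$$

Expand $\tau\varphi$ at the boundary point $x_j=(z_j,g(z_j))$. Since $\tau(\ell^2+\varepsilon\ell)\le2$, we have on $Q_j$
$$\tau\varphi=t_j+a_j\cdot z+\beta_jy+O(1),\qquad a_j=\tau\nabla_{x'}\varphi(x_j),\quad\beta_j=\tau\partial_d\varphi(x_j),$$
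where $t_j$ is a constant. Clearly $|a_j|+|\beta_j|\le C\tau$. Moreover $|g(z_j)|\le3\varepsilon\le b/2$, so (1) allows us to fix $c_1\in(0,1]$ with $\beta_j\ge2\mu$. Consequently
$$e^{t_j+a_j\cdot z+\mu y}\le Ce^{\tau\varphi-\mu y}\ \text{ on }Q_j,\qquad e^{\tau\varphi}\le Ce^{t_j+a_j\cdot z-\mu y}\ \text{ on }Q_j\cap\{y<4/\tau\}.$$
Apply Lemma 6, square, and sum over $j$. The boxes have bounded overlap, so
$$Z_1\le Cb^{-2}\big(\mathcal F+\delta\tau\|e^{\tau\varphi-\mu y}\nabla v\|+\delta Z_2\big).$$
Now (4) with $\kappa=e^{-\mu y}$ gives (5).

**Step 2: the interior.** Return to the original coordinates. Mollifying the indicator of $\{y>2/\tau\}$ gives a smooth $\eta$ with $\eta=0$ for $y\le1/\tau$, $\eta=1$ for $y\ge3/\tau$, and $|\nabla^k\eta|\le C\tau^k$ for $k\le2$.

In $\Omega$ we have $Lv=\operatorname{div}F-f\in L^2$, so $v\in H^2_{\rm loc}(\Omega)$. Hence $W=\eta w$, extended by zero, is admissible in Lemma 7. We have
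$$L(\eta v)=\eta Lv+2A\nabla\eta\cdot\nabla v+vL\eta .$$
By (4) with $\kappa=\min\{1,(4-\tau y)_+\}$, it follows that $\|e^{\tau\varphi}L(\eta v)\|\le C(\mathcal F+Z_1)$. Therefore
$$b^{1/2}\tau^{3/2}\|W\|+\tau\|X\cdot\nabla W\|\le C(\mathcal F+Z_1).\tag{6}$$

**Step 3: the thicker layer.** Almost everywhere in $\mathcal A$ we have $X\cdot\nabla y=\partial_d\varphi+O(\varepsilon)$. This quantity is bounded, and by (1) it is at least $cb$ where $0<y\le b/4$. Also $|\operatorname{div}X|\le C$, and $b\mu$ is large. Hence
$$\begin{aligned}2\int e^{-2\mu y}\,W\,X\cdot\nabla W&=\int(2\mu X\cdot\nabla y-\operatorname{div}X)e^{-2\mu y}W^2\\&\ge cb\mu\|e^{-\mu y}W\|^2-C\mu e^{-\mu b/2}\|W\|^2 .\end{aligned}$$
By Cauchy–Schwarz,
$$\tau^2\|e^{-\mu y}W\|\le Cb^{-2}\tau\|X\cdot\nabla W\|+Cb^{-1/2}\tau^2e^{-cb^2\tau}\|W\| .$$
Since $b\ge\tau^{-1/8}$, the factor $b^{-1/2}\tau^2e^{-cb^2\tau}$ is bounded. As $w=W$ for $y\ge3/\tau$, estimate (6) gives
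$$Z_2\le Cb^{-2}(\mathcal F+Z_1).\tag{7}$$

**Step 4: conclusion.** Since $\delta b^{-4}=c_0$, (5) and (7) give
$$Z_1\le Cb^{-2}\mathcal F+Cc_0(\mathcal F+Z_1).$$
Fix $c_0$ small. Then $Z_1\le Cb^{-2}\mathcal F$. The proposition follows from (6) and $\|w\|\le\tau^{-2}Z_1+\|W\|$. ∎

## 4. Growth estimates in flat domains

In this section $(A,\Omega)$ is $\varepsilon$-flat, $u$ is a Neumann solution in $B_2$, and $M(r)=M(0,r)$.

**Proposition 8.** *There are $\varepsilon_0,\gamma\in(0,1)$ and $n_0,C_0\ge1$ such that the following hold for $\varepsilon\le\varepsilon_0$.*

*(a) If $n\ge n_0$ and $M(2)\le2^nM(1)$, then $M(1)\le2^{n'}M(1/2)$, where*
$$n'=\big(1+C_0(\varepsilon^{1/4}+n^{-1/8})\big)\,n\le2n .$$

*(b) $M(1)\le C\,M(e_d/8,\,1/16)^\gamma M(2)^{1-\gamma}$.*

*Proof.* For $\vartheta\in C_c^\infty(\mathcal A)$, the function $v=\vartheta u$ satisfies (3) with $f=-A\nabla u\cdot\nabla\vartheta$ and $F=uA\nabla\vartheta$. Under (2), Proposition 5 therefore gives
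$$\|e^{\tau\varphi}\vartheta u\|\le C\tau\big\|e^{\tau\varphi}(|\nabla\vartheta|+|\nabla^2\vartheta|)(|u|+|\nabla u|)\big\| .\tag{8}$$

(a) Take $\vartheta=1$ on $\{\frac12-b\le|x|\le2-2b\}$, supported in $\{\frac12-2b\le|x|\le2-b\}$, with $|\nabla^k\vartheta|\le Cb^{-k}$ for $k\le 2$. On this support, $\varphi=-\log|x|+O(b)$. By (8) and Caccioppoli's inequality,
$$M(1)\le M(\tfrac12)+C\tau b^{-3}e^{Cb\tau}\big(2^\tau M(\tfrac12)+2^{-\tau}M(2)\big).$$
Since $b\tau\ge\tau^{7/8}$ and $b^{-1}\le\tau$, this implies
$$M(1)\le2^{C_1b\tau}\big(2^\tau M(\tfrac12)+2^{-\tau}M(2)\big).\tag{9}$$
Choose
$$b=c_0^{-1/4}\max\{\varepsilon^{1/4},n^{-1/8}\},\qquad \tau=\frac{n+1}{1-C_1b}.$$
If $\varepsilon_0$ is small and $n_0$ is large, then $b\le\min\{\frac18,\frac1{2C_1}\}$ and (2) holds. The contribution of $M(2)$ to (9) is at most $M(1)/2$. Hence $M(1)\le2^{1+(1+C_1b)\tau}M(1/2)$. Since $bn\ge1$, the exponent is at most $(1+Cb)n$. Adjusting $\varepsilon_0$ and $n_0$ once more ensures $n'\le2n$.

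(b) Take $b=\frac18$. Let $\vartheta=1$ on $B_{3/2}\setminus B(p,\frac1{24})$, supported in $B_{7/4}\setminus B(p,\frac1{32})$. We have $\varrho\le\frac98$ on $B_1$ and $\varrho\ge\frac{11}8$ outside $B_{3/2}$. So (8) and Caccioppoli's inequality give
$$M(1)\le C\big(e^{C\tau}M(p,\tfrac1{16})+e^{-c\tau}M(2)\big)$$
for all $\tau\ge\tau_0(d)$. Optimizing in $\tau$ proves (b). ∎

The error $n^{-1/8}$ in (a) is not summable over scales. The next lemma takes over once $\varepsilon n$ is small. It uses the classical Carleman estimate with half-integer powers of $|x|$ (compare [JK]).

**Lemma 9.** *There is $c_2>0$ with the following property. If $n\ge1$, $\varepsilon n\le c_2$ and $M(2)\le2^nM(1/8)$, then $M(2r)\le2^{Cn}M(r)$ for all $0<r\le1$.*

*Proof.* For $\tau\in\mathbb N+\frac12$ put $\|h\|_\tau=\||x|^{-\tau-d/2}h\|_{L^2(\mathbb R^d)}$. Suppose $-\Delta V=f-\operatorname{div}F$, where $V\in H^1$ and $f,F\in L^2$ have compact support in $\mathbb R^d\setminus\{0\}$. We first show that
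$$\tau\|V\|_\tau+\||x|\nabla V\|_\tau\le C\||x|^2f\|_\tau+C\tau\||x|F\|_\tau .\tag{10}$$
Use polar coordinates with $|x|=e^t$, and split $G=|x|F$ into its radial part $G_r$ and spherical part $G_S$. The equation becomes
$$(\partial_t^2+(d-2)\partial_t+\Delta_S)V=-|x|^2f+(\partial_t+d-2)G_r+\operatorname{div}_SG_S .$$
Multiply by $e^{-\tau t}$, take the Fourier transform in $t$, and expand in spherical harmonics. In degree $k$, with $s=\tau+i\xi$, the left side has symbol $(s-k)(s+k+d-2)$.

Put $D=|s|+k\ge\tau$. Since $|s-k|\ge\frac12$ and $D\le2\tau+2|s-k|$, the symbol has modulus at least $cD^2/\tau$. The first-order operators acting on $G$ cost a factor at most $CD$. Plancherel's theorem gives (10).

Now flatten and reflect $u$ as in (S1). We obtain an even solution $U$ of $\operatorname{div}(\widetilde A\nabla U)=0$ in $B_1$, with $|\widetilde A-I|\le C\varepsilon$. Let $m(r)$ be its $L^2$ norm on the upper half of $B_r$. Then $M(r/2)\le m(r)\le M(2r)$, so $m(1)\le2^nm(1/4)$.

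For $\rho\le\frac14$, take a standard cutoff $\vartheta$ equal to $1$ on $\{\rho/2\le|x|\le\frac12\}$ and supported in $\{\rho/4\le|x|\le\frac34\}$. Apply (10) with
$$V=\vartheta U,\qquad f=-\widetilde A\nabla U\cdot\nabla\vartheta,\qquad F=U\widetilde A\nabla\vartheta+(I-\widetilde A)\nabla V .$$
If $\varepsilon\tau$ is small, the last term of $F$ is absorbed. With $\tau'=\tau+d/2$, Caccioppoli's inequality then gives
$$(2\rho)^{-\tau'}m(2\rho)+4^{\tau'}m(\tfrac14)\le C\big((4/\rho)^{\tau'}m(\rho)+2^{\tau'}m(1)\big).$$
Choose $\tau=n+O(1)$ so that the last term is at most $4^{\tau'}m(\frac14)$. This choice is allowed if $c_2$ is small. We obtain $m(2\rho)\le2^{Cn}m(\rho)$ for all $\rho\le\frac14$.

For $r\le\frac18$ it follows that $M(2r)\le m(4r)\le2^{Cn}m(r/2)\le2^{Cn}M(r)$. For $\frac18\le r\le1$ the conclusion follows from the hypothesis. ∎

## 5. Proof of Theorem 1

### Normalization

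Assume (F). For $x\in\partial\Omega$ put
$$E(x,r)=x+A(x)^{1/2}B_r,\qquad \mathsf M(x,r)=\|u\|_{L^2(\Omega\cap E(x,r))}.$$
Within distance $Cr$ of $x'$, the function $g$ is an affine function plus a function with Lipschitz constant at most $\omega(2Cr)$. Extend the latter to $\mathbb R^{d-1}$ with the same constant. Then substitute $\tilde x\mapsto x+rA(x)^{1/2}O\tilde x$, where the rotation $O$ makes the graph of the affine function horizontal.

This identifies $E(x,2r)$ with $B_2$ and produces an $\varepsilon(r)$-flat pair, where
$$\varepsilon(r)=C\big(r+\omega(Cr)\big),\qquad C=C(d,\Lambda),$$
provided this number is small. We take $\omega_*$ and $R_0$ small enough that this holds, with $\varepsilon(r)\le\varepsilon_0$, for all $r\le R_0$. Section 4 then applies to $\mathsf M(x,\cdot)$ at each such scale.

**Lemma 10.** *Assume (F). There is $C_*=C_*(d,\Lambda)$ with the following property. Let $x_0\in\overline\Omega$, $C_*s\le R_0$ and $0<\kappa\le1$, and let $u$ be a Neumann solution in $B(x_0,C_*s)$. Then for every $x\in\overline\Omega\cap B(x_0,s)$,*
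$$M(x_0,s)\le C\,M(x,\kappa s)^\gamma M(x_0,C_*s)^{1-\gamma},$$
*where $C$ and $\gamma\in(0,1)$ depend only on $d,\Lambda,\kappa$.*

*Proof.* If $\operatorname{dist}(x_0,\partial\Omega)\ge4s$, iterate the three-ball inequality (S2) along chains of balls.

Otherwise $B(x_0,s)\subset E(x_1,5\sqrt\Lambda s)$, where $x_1$ is a nearest boundary point. Proposition 8(b) reduces the claim to estimating $u$ on an ellipsoid whose size and distance from $\partial\Omega$ are comparable to $s$. The set $\Omega\cap B(x,\kappa s)$ contains a ball whose radius and distance from $\partial\Omega$ are at least $c\kappa s$. Since $\Omega$ is a Lipschitz epigraph, this ball can be joined to each point of the ellipsoid by a path of length at most $C(d,\Lambda)s$ that stays at distance at least $c\kappa s$ from $\partial\Omega$. Apply (S2) along these paths. ∎

### Boundary centres

Now assume (D). Let $x_0\in\partial\Omega\cap B_{2\theta R}$. Put $r_0=R/(4\sqrt\Lambda)$, $r_k=2^{-k}r_0$ and $\varepsilon_k=\varepsilon(r_k)$. By (D), $\sum_k\varepsilon_k^{1/8}\le C$.

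For small $\theta$ we have $B_{\theta R}\subset E(x_0,r_0)$ and $E(x_0,2r_0)\subset B_R$. Hence
$$\mathsf M(x_0,2r_0)\le M(0,R)\le2^N\mathsf M(x_0,r_0).\tag{11}$$
Define
$$\nu_0=N+n_0,\qquad \nu_{k+1}=\big(1+C_0(\varepsilon_k^{1/4}+\nu_k^{-1/8})\big)\nu_k\le2\nu_k .$$
By Proposition 8(a) and induction, $\mathsf M(x_0,2r_k)\le2^{\nu_k}\mathsf M(x_0,r_k)$ for all $k$.

Let $k_*$ be the first index with $15\varepsilon_{k_*}\nu_{k_*}\le c_2$. For $k<k_*$ we have $\nu_k^{-1/8}\le C\varepsilon_k^{1/8}$. Therefore
$$\nu_k\le\nu_0\prod_j(1+C\varepsilon_j^{1/8})\le CN\qquad\text{for }k\le k_* .$$
Since $\varepsilon_k\to0$, this also shows that $k_*$ is finite. Next,
$$\mathsf M(x_0,2r_{k_*})\le2^{(1+2+4+8)\nu_{k_*}}\,\mathsf M(x_0,r_{k_*}/8).$$
So Lemma 9 applies with $n=15\nu_{k_*}$, and gives $\mathsf M(x_0,2r)\le2^{CN}\mathsf M(x_0,r)$ for all $r\le r_{k_*}$.

The doubling exponent is thus at most $CN$ at every scale $r_k$. Using (11) and comparing balls with ellipsoids, we obtain
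$$M(x_0,t)\le(2t/s)^{CN}M(x_0,s)\qquad\text{for }0<s\le t\le R/2 .\tag{12}$$

### Interior centres

Let $x\in\Omega\cap B_{\theta R}$ and $h=\operatorname{dist}(x,\partial\Omega)$. A nearest boundary point $x_0$ lies in $B_{2\theta R}$.

If $r\ge2h$, then $B(x_0,r/2)\subset B(x,r)$ and $B(x,2r)\subset B(x_0,3r)$, so (12) gives the result.

For smaller $r$, let $c$ be the constant in (S2). Lemma 10 with $s=5h$, combined with (12), gives
$$M(x,4h)\le M(x_0,5h)\le2^{CN}M(x,ch).$$
This settles $ch\le r<2h$, and (S2) then settles $r<ch$. ∎

## 6. Zero sets

### Proof of Theorem 2

We follow the subdivision scheme of [Lo, LMNN], also used in [CZZ]. The new inputs are Proposition 8 and Lemma 9.

For a closed cube $q\subset\mathbb R^{d-1}$ of side $\ell=\ell(q)$, let $\Gamma_q$ be the graph of $g$ over $q$, and let $x_q\in\Gamma_q$ lie over the centre. Put
$$T_q=\{x:x'\in q,\ 0\le x_d-g(x')\le\ell\}\subset B(x_q,C_3\ell),\qquad C_3=C_3(d,\Lambda).$$
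Fix $K=K(d,\Lambda)$ so large that, for small $\ell$ and all $x\in\Gamma_q$,
$$B(x,4C_*C_3\ell)\subset E(x,K\ell)\subset E(x_q,2K\ell).$$
For a parameter $n_*\ge\max\{n_0,d\}$, define
$$n(x,r)=\max\Big\{n_*,\ \log_2\frac{\mathsf M(x,2r)}{\mathsf M(x,r)}\Big\},\qquad n_q=\sup_{x\in\Gamma_q}n(x,K\ell),\qquad \mathsf M_q=\mathsf M(x_q,2K\ell).$$

Let $q_0$ be centred at $0$ with side $cR$, where $c$ is small enough that all these ellipsoids lie in $B_R$ for $q\subset q_0$. For small $\theta$ we have $\overline\Omega\cap B_{\theta R}\subset T_{q_0}$, and hence $n_{q_0}\le n_*+N$.

Proposition 8(a) gives
$$n(x,r/2)\le(1+\beta)\,n(x,r),\qquad \beta=C_0\big(\varepsilon(R_0)^{1/4}+n_*^{-1/8}\big)\le1 .\tag{13}$$
Iterating (13) a bounded number of times gives $M(x_q,\kappa\ell)\ge2^{-C_\kappa n_q}\mathsf M_q$ for each fixed $\kappa\in(0,1]$. Lemma 10 and (S3) then give, respectively,
$$M(x,\kappa\ell)\ge2^{-C_\kappa n_q}\mathsf M_q\qquad\text{for }x\in T_q,\tag{14}$$
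$$\ell^{d/2}\sup_{\Gamma_q}|u|\ge2^{-C_4n_q}\mathsf M_q .\tag{15}$$
The constant $C_4$ depends only on $d,\Lambda$, and not on $n_*$.

We choose the parameters in the following order. First fix a large integer $k=k(d,\Lambda)$, as required below. The *children* of $q$ are its $J=2^{k(d-1)}$ subcubes of side $2^{-k}\ell$. Next take $n_*$ large, and finally $\omega_*$ and $R_0$ small, so that
$$(1+\beta)^k\le1+\frac1{4J},\qquad 60\,n_*\,\varepsilon(R_0)\le c_2 .$$

**Cubes with $n_q>4n_*$.** We claim that some child $q'$ has $n_{q'}\le n_q/2$.

Suppose not. Then each $\Gamma_{q'}$ contains a point $x$ with $n(x,2^{-k}K\ell)>n_q/2$. By (13), $n(x,2^{-j}K\ell)>n_q/4>n_*$ for $0\le j\le k$. It follows that
$$\mathsf M(x,2^{-k}K\ell)\le2^{-kn_q/4}\,\mathsf M(x,K\ell)\le2^{-kn_q/4}\,\mathsf M_q .$$
Local boundedness on each child, together with $n_q>4d$, gives
$$\ell^{d/2}\sup_{\Gamma_q}|u|\le C2^{kd/2-kn_q/4}\mathsf M_q\le C2^{-kn_q/8}\mathsf M_q .$$
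This contradicts (15) if $k=k(d,\Lambda)$ is large, and the claim follows.

By (13), every child satisfies $n_{q'}\le(1+\frac1{4J})n_q$. Hence
$$\frac1J\sum_{q'\text{ child of }q}n_{q'}\le\Big(1-\frac1{4J}\Big)n_q .\tag{16}$$

**Cubes with $n_q\le4n_*$.** By (13), $\mathsf M(x,2K\ell)\le2^{60n_*}\mathsf M(x,K\ell/8)$ for all $x\in\Gamma_q$. Lemma 9 shows that $n_{q'}\le Cn_*$ for *every* cube $q'\subset q$.

Apply (15) and the Hölder estimate (S1) to such a cube $q'$. They show that $u$ has no zero within distance $c\ell(q')$ of a point where $|u|$ attains its maximum on $\Gamma_{q'}$. So there is $i_0=i_0(d,\Lambda)$ such that every $q'\subset q$ has a descendant $q''$, exactly $i_0$ generations below it, with no zero of $u$ in $T_{q''}$.

**Summation.** Give a cube $q$ of generation $j$ below $q_0$ the weight $J^{-j}n_q$. Let $S_j$ be the total weight of those cubes of generation $j$ for which $T_q$ contains a zero of $u$. Along each chain of descendants, *stop* at the first cube with $n_q\le4n_*$.

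By (16), the cubes of generation $i$ with no stopped strict ancestor have total weight at most $(1-\frac1{4J})^in_{q_0}$. If a cube is stopped in generation $i\le j$, its descendants contribute to $S_j$ at most $C(1-J^{-i_0})^{\lfloor(j-i)/i_0\rfloor}$ times its weight. Summing over $i$, we obtain
$$S_j\le CN\,2^{-\sigma kj}\qquad\text{for some }\sigma=\sigma(d,\Lambda)>0 .\tag{17}$$

The boundary zeros are therefore covered by at most $CN2^{kj(d-1-\sigma)}$ sets of diameter at most $C2^{-kj}R$. This proves (a).

For (b), observe that the sets
$$P_q=\{x\in T_q:x_d-g(x')\ge2^{-k}\ell(q)\}$$
cover $\Omega\cap T_{q_0}$. Cover each $P_q$ by boundedly many balls $B(x,\kappa\ell(q))$ with $x\in P_q$, where $\kappa$ is small and fixed. By (14) and (S4),
$$\mathcal H^{d-1}(\{u=0\}\cap P_q)\le Cn_q\,\ell(q)^{d-1}.$$
By (17), the total is at most $CR^{d-1}\sum_jS_j\le CNR^{d-1}$. By (a), the boundary contributes nothing. ∎

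### Proof of Corollary 3

Normalize $\|\phi\|_{L^2(D)}=1$, and note that $\lambda\ge c_D>0$. The function $u(x,t)=e^{\sqrt\lambda t}\phi(x)$ is harmonic in the $C^1$ domain $D\times\mathbb R$ and has zero Neumann data.

Fix a small $s>0$. We have $M((x,0),1)\le e^{C\sqrt\lambda}$ for all $x\in\overline D$, and $M((x,0),s)\ge c_s>0$ for some $x$. Since $\overline D$ is compact and connected, boundedly many applications of Lemma 10 and (S2) give
$$M((x,0),s)\ge e^{-C_s\sqrt\lambda}\qquad\text{for all }x\in\overline D .$$
Thus $N\le C\sqrt\lambda$ on balls of any fixed small radius centred on $\overline D\times\{0\}$.

Theorem 2(b), (S4) and a finite covering now give $\mathcal H^n(\{\phi=0\}\times[-c,c])\le C\sqrt\lambda$. This proves the nodal bound. Theorem 1 and (S2) give the bound on the vanishing order in the same way. ∎

## 7. Proof of Theorem 4

We use the following theorem of Huang and Jiang [HJ]. Let $U$ be a nonconstant solution in $B_2$ of a uniformly elliptic equation $\operatorname{div}(\widetilde A\nabla U)=0$, with $\widetilde A\in C^\alpha$. Suppose that, for some $n\ge1$,
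$$\|U-U(x)\|_{L^2(B(x,2r))}\le2^n\|U-U(x)\|_{L^2(B(x,r))}\qquad\text{whenever }B(x,2r)\subset B_2 .$$
Then $\mathcal H^{d-2}(\{\nabla U=0\}\cap B_{1/2})\le e^{Cn^2}$, where $C$ depends only on $d$, $\alpha$ and the bounds on $\widetilde A$.

**The doubling hypothesis.** Let $\theta_1$ be the constant of Theorem 1, and let $R'=cR$ with $c$ small. Let $t=u(x)$ for some $x\in\overline\Omega\cap B_{R'}$. Local boundedness and the Poincaré and Caccioppoli inequalities give, for $\theta\le c\theta_1/2$,
$$\|u-t\|_{L^2(\Omega\cap B_{R'})}\le CR\|\nabla u\|_{L^2(\Omega\cap B_R)},\qquad R\|\nabla u\|_{L^2(\Omega\cap B_{\theta R})}\le C\|u-t\|_{L^2(\Omega\cap B_{\theta_1R'})}.$$
By Theorem 1, all these functions $u-t$ have doubling exponent at most $C(1+N')$, for all centres in $\overline\Omega\cap B_{\theta_1R'}$ and all radii up to $\theta_1R'$. On a smaller ball, this property is preserved, up to constants, by bi-Lipschitz changes of variables and by even reflection.

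**A reflection with Hölder coefficients.** Flatten the boundary as in (S1). The new coefficients $\widetilde a_{ij}(z,y)$ are $C^\alpha$. Put $e(z)=(\widetilde a_{id}/\widetilde a_{dd})_{i<d}(z,0)$. With a standard mollifier $\rho_y$ at scale $y$ on $\mathbb R^{d-1}$, define
$$\Theta(z,y)=\big(z-y\,(e*\rho_y)(z),\ y\big).$$
The first derivatives of $y\,(e*\rho_y)$ are convolutions of $e$ with smooth compactly supported kernels at scale $y$. Hence $\Theta$ is $C^{1,\alpha}$ up to $y=0$, and
$$D\Theta(z,0)=\begin{pmatrix}I&-e(z)\\0&1\end{pmatrix}.$$
So $\Theta$ is a local $C^{1,\alpha}$ diffeomorphism of the closed half-space.

In the new coordinates the coefficient matrix is $D\Theta\,\widetilde A\,D\Theta^T/\det D\Theta$. Its $(i,d)$ entries vanish on $y=0$ for $i<d$. Even reflection therefore produces an equation with $C^\alpha$ coefficients in a ball of radius comparable to $R$.

The reflected solution satisfies the doubling hypothesis with $n=C(1+N')$. Its critical set contains the image of the critical set of $u$, including the boundary critical points. After rescaling, the theorem of Huang and Jiang gives the result. ∎
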